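\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}[.]
\titleformat{\subsubsection}[runin]{\normalfont\itshape}{\thesubsubsection.}{.3em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\MM}{\mathbb M}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
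\newcommand{\bW}{\mathbf W}
\newcommand{\bK}{\mathbf K}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bd}{\mathbf d}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fj}{\mathfrak j}
\newcommand{\llog}{\lvert\log\lambda\rvert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Universal Conductance Fluctuations for the Anderson Model in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Landauer conductance of the two-dimensional Anderson model with a weak Gaussian potential of strength $\lambda$. The length and the width of the sample both exceed the mean free path by a small power of $\lambda^{-1}$. The mean conductance is of order $\lambda^{-2}$ and obeys Ohm's law. We prove that the deviation from the mean converges, without rescaling, to a Gaussian random variable. Its variance is explicit and is determined by the contacts alone: it does not depend on the disorder strength, the size of the sample, or the Fermi energy. For strongly coupled contacts we obtain the universal value predicted by Altshuler and by Lee and Stone. No absorption or dephasing is imposed inside the sample.
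\end{abstract}

\section{Introduction}

To leading order, the conductance of a disordered metal is a classical quantity given by Ohm's law. In 1985, Altshuler \cite{Alt} and Lee and Stone \cite{LS} predicted that it is nevertheless not self-averaging, provided the electrons keep their phase across the sample. The conductances of macroscopically identical samples should differ by an amount of order $e^2/h$, however large or clean the samples are. This effect, called \emph{universal conductance fluctuations}, is one of the basic phenomena of mesoscopic physics.

In this paper we prove the prediction for the two-dimensional Anderson model, in a window of sample sizes inside the diffusive regime. We first describe the physical background. The precise statements are in Section \ref{sec:results}.

\subsection{Conductance fluctuations}
Let $g$ be the conductance, in units of $e^2/h$, of a sample of linear size $L$ with diffusion constant $D$. According to Thouless \cite{Th}, $g$ is comparable to the number of energy levels in a window of width $E_c=D/L^2$. Altshuler and Shklovskii \cite{AS} found that the variance of this number is of order one. They also observed that level fluctuations account for only part of $\Var g$; the rest comes from fluctuations of the diffusion constant. For spinless electrons with time reversal symmetry in a straight sample of length $L$, diagrammatic perturbation theory \cite{Alt,LS,LSF} gives
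\begin{equation}\label{LSformula}
\Var g\;\approx\;\frac{12}{L^4}\sum_n\frac1{\kappa_n^2}\,.
\end{equation}
Here $\kappa_n$ are the eigenvalues of $-\Delta$ in the sample, with Dirichlet conditions at the contacts. The right-hand side depends only on the shape of the sample. For a thin wire it equals $2/15$.

Erd\H{o}s and Knowles \cite{EK1,EK2}, motivated by this theory, proved the Altshuler--Shklovskii formulas for the eigenvalues of random band matrices. The conductance itself is not a function of the eigenvalues. It involves the eigenvectors, and it is defined for an open system at a real energy.

\subsection{The Anderson model at weak disorder}
The standard microscopic model of a disordered metal is $H=H_0+\lambda V$, where $H_0$ is the hopping operator of the square lattice and $V$ is an independent random potential. For small $\lambda$ the mean free path is of order $\lambda^{-2}$, while the localization length is expected to be exponentially large in $\lambda^{-2}$. Between these two lengths the sample should be a metal with $g\asymp\lambda^{-2}$. Thus \eqref{LSformula} concerns an effect of relative size $\lambda^2$. This is far below the error with which local laws determine $g$.

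\subsection{Outline of results}
We attach two reservoirs to a torus of size $L$, where $L\gg\lambda^{-2}$ and $L\le\lambda^{-2-\rho}$ for a small absolute constant $\rho$. The contact regions have arbitrary smooth profiles. We prove Ohm's law for $\E g$ and a central limit theorem for $g-\E g$, with an explicit limiting variance (Theorem \ref{thm:main}). The variance is a sum of two terms, which correspond to the two mechanisms of \cite{AS}. For strongly coupled parallel contacts it tends to \eqref{LSformula} (Theorem \ref{thm:ideal}). We also show that no state at the Fermi energy stays in the sample for much longer than the diffusion time (Theorem \ref{thm:gap}).

\subsection{Summary of previous related results}

\subsubsection*{Wires}
In quasi-one-dimensional samples, conductance fluctuations are described by the DMPK equation for the transfer matrix; see \cite{Bee}. Diffusion limits for the transfer matrix of the Anderson model on a strip were derived in \cite{BD,BBD,VV}. There $\lambda\to0$ at fixed width, so the strip is much narrower than the mean free path and there is no transverse diffusion. We know of no published proof of \eqref{LSformula} for a two-dimensional Anderson model.

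\subsubsection*{Quantum diffusion}
Erd\H{o}s, Salmhofer and Yau \cite{ESY} proved diffusion up to times $\lambda^{-2-c}$ in dimensions $d\ge3$. Black, Drogin and Hern\'andez \cite{BDH2} proved diffusion of the resolvent on such scales for all $d\ge2$, with Gaussian potential. This is the work closest to ours. It identifies the leading order of averages of $|G_{xy}|^2$, but not the size or the law of their fluctuations.

\subsubsection*{Band matrices}
For band matrices, quantum diffusion is now known on much longer time scales; see \cite{YY,DYYY,LY}. These models have many random variables per row, whereas the Anderson model has one.

\subsubsection*{Conventions}
The constants $C,c>0$ may depend on the fixed data $E,\alpha,w_1,w_2,\tau$ introduced below. A quantity is \emph{negligible} if it is $O(\lambda^k)$ for every $k$. An event has \emph{overwhelming probability} if its complement has negligible probability. We write $\|\cdot\|_{p\to q}$ for the norm from $\ell^p$ to $\ell^q$, $\|\cdot\|$ for $\|\cdot\|_{2\to2}$, and $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm. The entrywise product of matrices is $A\circ A'$, and the entrywise conjugate is $\bar A$. We identify functions with multiplication operators, and $\diag A$ is the function $x\mapsto A_{xx}$.

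\section{Setup and Results}\label{sec:results}

\subsection{Definitions and assumptions}
Fix $\alpha\in\mathbb N$ and set
\[
\MM=(\R/\alpha\Z)\times(\R/\Z)\,,\qquad \T=(\Z/\alpha L\Z)\times(\Z/L\Z)\,,\qquad N=|\T|=\alpha L^2\,.
\]
The Hamiltonian on $\ell^2(\T)$ is $H=H_0+\lambda V$. Here $H_0$ is the adjacency matrix of $\T$, and the $V_x$ are independent standard Gaussians. The symbol of $H_0$ is $e(p)=2\cos p_1+2\cos p_2$, and the velocity is $v=\nabla e$.

Fix an energy $E$ with $0<|E|<4$. The Fermi curve $\mathcal F=\{e=E\}$ is a smooth convex curve, invariant under $p\mapsto-p$. Its curvature does not vanish, since it is a nonvanishing multiple of $(\cos p_1+\cos p_2)(1-\cos p_1\cos p_2)$. Define the density of states $\nu$ and the normalized average $\langle\cdot\rangle$ over $\mathcal F$ by
\[
\nu\,\langle h\rangle=\frac1{(2\pi)^2}\int_{\mathcal F}h\,\frac{\dd l}{|v|}\,,\qquad\langle1\rangle=1\,.
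\]
The scattering rate, the diffusion constant, the Thouless energy, and our small parameter are
\begin{equation}\label{scales}
\Gamma=2\pi\nu\lambda^2\,,\qquad D=\frac{\langle|v|^2\rangle}{2\Gamma}\,,\qquad E_c=\frac D{L^2}\,,\qquad \delta=\sqrt{E_c/\Gamma}\;\asymp\;\frac{\lambda^{-2}}L\,.
\end{equation}

The \emph{contacts} are two fixed nonnegative functions $w_1,w_2\in C^\infty(\MM)$, neither identically zero. Set
\[
w=w_1+w_2\,,\qquad\gamma_j(x)=\tfrac12E_c\,w_j(x/L)\,,\qquad\gamma=\gamma_1+\gamma_2\,.
\]
We couple each site $x$ with strength $\gamma_j(x)$ to an ideal one-channel lead that ends in reservoir $j$. The Green function of the open system and the \emph{Landauer conductance} are then
\begin{equation}\label{defg}
G=(H-E-\ii\gamma)^{-1}\,,\qquad g=4\Tr\gamma_1G\gamma_2G^*\,;
\end{equation}
see \cite{FL,Bee}. The inverse exists almost surely, because the determinant is a nonzero polynomial in $V$. The scattering matrix $S_{jk}=\delta_{jk}+2\ii\gamma_j^{1/2}G\gamma_k^{1/2}$ is unitary, and $g=\Tr S_{12}S_{12}^*$. In particular $0\le g\le N$. The main case of interest is that of disjointly supported contacts, so that $\gamma=0$ in the sample between them.

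The limit is expressed through the corresponding classical problem on $\MM$:
\begin{equation}\label{classical}
\cG=(-\Delta+w)^{-1}\,,\qquad u=\cG w_2\,,\qquad\fj=|\nabla u|^2\,,\qquad\fe=|\nabla u|^2+w_1u^2+w_2(1-u)^2\,.
\end{equation}
Thus $u$ is the voltage when the reservoirs are held at $0$ and $1$, and $\fe$ is the density of dissipated power.

\subsection{The conductance}

\begin{theorem}[Universal conductance fluctuations]\label{thm:main}
There is an absolute constant $\rho>0$ with the following property. Fix $\tau\in(0,\rho)$ and let $\lambda\to0$ with
\begin{equation}\label{window}
\lambda^{-2-\tau}\;\le\;L\;\le\;\lambda^{-2-\rho}\,.
\end{equation}
Then the following holds.
\begin{enumerate}
\item[(i)] $\E g=2\pi\nu D\,\big(\int_\MM\fe+o(1)\big)$.
\item[(ii)] $\Var g\to\sigma^2$, where
\begin{equation}\label{sigma}
\sigma^2\;=\;4\Tr(\cG\fe)^2+8\Tr(\cG\fj)^2\;>\;0\,.
\end{equation}
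\item[(iii)] $g-\E g$ converges in distribution to a centred Gaussian of variance $\sigma^2$.
\end{enumerate}
\end{theorem}

The number $\sigma^2$ is independent of $\lambda$, $L$ and $E$. When the contacts are strong, it is also independent of their profiles.

\begin{theorem}[The leading term for ideal contacts]\label{thm:ideal}
Let $w_j(\xi)=\kappa\,\omega_j(\xi_1)$, where $\omega_j$ is smooth, positive on an open arc $I_j\subset\R/\alpha\Z$, and zero elsewhere. Suppose that the complement of $I_1\cup I_2$ consists of two arcs of lengths $h_1,h_2>0$. Then, as $\kappa\to\infty$, we have $\int\fe\to h_1^{-1}+h_2^{-1}$ and
\[
\sigma^2\;\longrightarrow\;\mathsf v(h_1)+\mathsf v(h_2)\,,\qquad\mathsf v(h)=\frac{12}{\pi^4}\sum_{m\ge1}\sum_{n\in\Z}\frac1{(m^2+4h^2n^2)^2}\,.
\]
\end{theorem}

Here the sample consists of two cylinders in parallel. Each contributes $\mathsf v(h)$, which is \eqref{LSformula} for a cylinder with ratio $h$ of length to circumference. As $h\to\infty$ we have $\mathsf v(h)\to2/15$.

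The last result is the reason that no absorption is needed in \eqref{defg}.

\begin{theorem}[Absence of long-lived states]\label{thm:gap}
Assume \eqref{window} and set $\eta_*=\delta E_c$. With overwhelming probability, $\|(H-E-\ii\gamma-\ii\eta)^{-1}\|\le2/\eta_*$ for all $\eta\in[0,\eta_*]$.
\end{theorem}

\begin{remark}
Formula \eqref{sigma} also covers weak contacts. Replace $w_j$ by $\kappa w_j$ and let $\kappa\to0$. Then $u$ tends to a constant, $\fj=O(\kappa^2)$, and $\cG$ is dominated by its constant mode. Hence $\sigma^2\to4(\int w_1)^2(\int w_2)^2/(\int w)^4$. For equal contacts this is $1/4$, the random matrix value for a chaotic cavity with tunnel contacts \cite{BB}.
\end{remark}

\subsection{Structure of the proof}
In Section \ref{sec:det} we rewrite $g$ in terms of currents, in the spirit of \cite{KSL}. We then express it as a Taylor coefficient of the logarithm of a determinant, as in \cite{Naz}. That section also contains the deterministic estimates.

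Section \ref{sec:local} proves a local law. The combination of $\ell^p\to\ell^q$ bounds, matrix concentration and self-consistent equations used there comes from \cite{BDH1,BDH2}. The removal of the absorption in Section \ref{sec:removal} is an additional argument.

The variance is computed in Section \ref{sec:proof}. We apply the Gaussian interpolation formula (see \cite{HPS}) three times. The third derivative of a log-determinant is a triangle of Green functions, so the remainder is exactly the trace of the cube of one matrix $\bT$, an entrywise product of two Green functions. It is therefore enough to know $\bT$ up to a small error in operator norm, together with a bound on its Hilbert--Schmidt norm. This is how a crude local law determines an effect of relative size $\lambda^2$. We find $\E\bT$ from a $T$-equation of the type introduced in \cite{EKYY}. These two norms are also combined, for blocks of a band matrix resolvent, in \cite{LY}.

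\subsection{Outlook}
Three restrictions of our results should be noted. The potential is Gaussian. The exponent $\rho$ is small and we do not compute it, whereas the theorem should hold for far larger $L$. Finally, the leads are attached weakly over regions of macroscopic size, and the ideal limit $\kappa\to\infty$ is taken after $\lambda\to0$.

We do not expect Theorem \ref{thm:main} to hold in three dimensions in the window \eqref{window}. Heuristically, the empirical variance of $V$ fluctuates by $N^{-1/2}$, which adds a classical term of order $g^2/N$ to $\Var g$. This term is of order $\delta^2$ for $d=2$. For $d=3$ it is of order $\lambda^{-4}/L$, which is small only when $L\gg\lambda^{-4}$.

\section{The renormalized resolvent}\label{sec:det}

From now on we assume \eqref{window}. We replace $\gamma_1$ by $\gamma_1+\eta$, and hence $\gamma$ by $\gamma+\eta$, where $\eta\in[\lambda^{100},\eta_*]$. All estimates are uniform in $\eta$. Since $\eta=o(E_c)$, this does not affect any limit involving $w_1$. We return to $\eta=0$ in Section \ref{sec:conclusion}.

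We write $X\prec Y$ if $|X|\le\lambda^{-C_0\rho}Y$ with overwhelming probability, for some absolute constant $C_0$. Thus $\delta^{-1}\prec1$, $\llog\prec1$, $N\prec\lambda^{-4}$ and $\eta_*^{-1}\prec\lambda^{-2}$. The constant $C_0$ is enlarged finitely many times, and $\rho$ is then chosen so that $C_0\rho<1/100$. Because $\|G\|\le\lambda^{-100}$, estimates with $\prec$ may be used inside expectations.

\subsection{Chains and loop integrals}
Let $m=\lim_{\varepsilon\downarrow0}(2\pi)^{-2}\int(e(p)-E-\ii\varepsilon)^{-1}\dd p$, so that $\im m=\pi\nu$. Define
\[
\zeta_+=E+\lambda^2m\,,\qquad\zeta_-=\bar\zeta_+\,,\qquad M_\pm=(H_0-\zeta_\pm)^{-1}\,,\qquad M=(H_0-\zeta_+-\ii\gamma)^{-1}\,.
\]
Note that $\zeta_+-\zeta_-=\ii\Gamma$. Both $G$ and $M$ are symmetric, so $G^*=\bar G$ and $M^*=\bar M$.

Let $\psi_q(x)=e^{\ii q\cdot x}$, where $q\in(-\pi,\pi]^2$ belongs to the dual lattice of $\T$. We identify $\psi_q$ with $e^{\ii Lq\cdot\xi}$. In this way $\ell^2(\T)$ becomes a subspace of $L^2(\MM)$, and operators are extended by zero. We write $y(\mathsf p)$ for the Fourier multiplier with symbol $y$.

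\begin{definition}
An operator $Y=\sum_q\psi_q\,y_q(\mathsf p)$ is \emph{slow of size $\varepsilon$} if
\[
\sum_q(1+L|q|)^k\|y_q\|_{C^k}\le C_k\,\varepsilon\lambda^2\qquad\text{for all }k\,.
\]
A function $h$ on $\T$ is \emph{smooth} if $\lambda^2h$ is slow of size $1$. A \emph{chain} of length $j$ is a product $M_{s_1}Y_1M_{s_2}\cdots Y_{j-1}M_{s_j}$ with signs $s_i=\pm$ and slow $Y_i$ of size at most $1$. Its size is the product of the sizes of the $Y_i$.
\end{definition}

For example, $\gamma$ is slow of size $\delta^2$. If $h$ is smooth then $[H_0,h]=\sum_q\hat h(q)\psi_q\,(e(\mathsf p+q)-e(\mathsf p))$ is slow of size $\delta$. Transposes and conjugates of chains are chains.

We have $M=\sum_{n\ge0}M_+(\ii\gamma M_+)^n$, and $\delta$ is bounded by a positive power of $\lambda$. So for every $k$, up to an error $O(\lambda^k)$, $M$ is a finite sum of chains. The same holds for alternating products of $M$ or $\bar M$ with slow operators. We omit these errors below.

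A chain of size $\varepsilon$ is a sum of operators $\psi_{q_1}\mathsf m(\mathsf p)$ with
\begin{equation}\label{mult}
\mathsf m(p)=\lambda^{2j-2}\,y(p)\prod_{i=1}^j\frac1{e(p+q_i)-\zeta_{s_i}}\,,
\end{equation}
where $q_j=0$ and the sum of $(1+L\max_i|q_i|)^k\|y\|_{C^k}$ over all terms is at most $C_k\varepsilon$. In particular, the terms with $\max_i|q_i|>\lambda^2$ are negligible.

\begin{lemma}[Loop integrals]\label{lem:loop}
Consider \eqref{mult} with arbitrary $q_i$ and a fixed smooth $y$. Let $I=N^{-1}\sum_p\mathsf m(p)$. In (i)--(iii) suppose that $j\ge2$.
\begin{enumerate}
\item[(i)] $|I|\le C$.
\item[(ii)] If $|q_i|\le r$ for all $i$, where $\lambda^2\le r\le C\lambda^{3/2}$, then
\[
I=\lambda^{2j-2}\nu\,\Big\langle y\int_\R\frac{\dd s}{\prod_i(s+q_i\cdot v-\zeta_{s_i})}\Big\rangle+O\big(r^2\lambda^{-2}\llog\big)\,.
\]
\item[(iii)] If $|q_i-q_{i'}|\ge\lambda^{3/2}$ for some $i,i'$, then $|I|\le C\lambda^{1/2}\llog^2$.
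\item[(iv)] If $|q_i|\le\lambda^2$ for all $i$, then $|\mathsf m(\mathsf p)_{xx'}|\le C\llog(1+|x-x'|)^{-1/2}$.
\end{enumerate}
The constants are linear in a $C^k$ norm of $y$, and differences of momenta are taken modulo $2\pi$.
\end{lemma}

\begin{proof}
Each derivative of $\mathsf m$ costs at most a factor $C\lambda^{-2}$, and $L\ge\lambda^{-2-\tau}$. By Poisson summation we may therefore replace sums over $p$ by integrals, up to negligible errors.

For (i), bound all but two denominators from below by $c\lambda^2$. Then use Cauchy--Schwarz and $\int|e-\zeta_\pm|^{-2}\le C\lambda^{-2}$.

For (ii), the region $|e(p)-E|\ge c$ contributes $O(\lambda^2)$. In the rest, use as coordinates $s=e(p)$ and the nearest point $\hat p\in\mathcal F$. We have $e(p+q_i)=s+q_i\cdot v(\hat p)+O(r^2+r|s-E|)$. Dropping the error term changes each denominator by a factor $1+O(r^2\lambda^{-2})$. Replacing $y$ and the Jacobian by their values at $\hat p$ costs $O(r+\lambda^2\llog)$. Extending the $s$-integral to $\R$ costs $O(\lambda^2)$.

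For (iii), set $r=\lambda^{3/2}$. It suffices to estimate $\lambda^2\int|e(p)-\zeta_+|^{-1}|e(p+q)-\zeta_+|^{-1}\dd p$ for $|q|\ge r$. Fix a small $c_1>0$ and distinguish three regions.
\begin{itemize}
\item The region where $|e(p)-E|$ or $|e(p+q)-E|$ exceeds $c_1r$ contributes $O(\lambda^2r^{-1}\llog)$.
\item The region $|2p+q|\le r$ consists of four discs of diameter $r$. It contributes $O(r)$ by Cauchy--Schwarz.
\item In the remaining region, $p$ and $p+q$ lie within $Cc_1r$ of $\mathcal F$, and $p+q$ is at distance at least $r$ from both $p$ and $-p$. The Gauss map of $\mathcal F$ is odd and bi-Lipschitz, so $|v(p)\wedge v(p+q)|\ge cr$. This is the Jacobian of $p\mapsto(e(p),e(p+q))$. By B\'ezout's theorem the number of regular preimages of a point is bounded. Changing variables gives $O(\lambda^2r^{-1}\llog^2)$.
\end{itemize}

For (iv), the part of $\mathsf m$ away from $\mathcal F$ is smooth and has a rapidly decaying kernel. On a level curve $\{e=s\}$ near $\mathcal F$, the function $\mathsf m$ and its tangential derivatives are bounded by $C\lambda^{2j-2}(|s-E|+\lambda^2)^{-j}$. Stationary phase on each curve gives a factor $(1+|x-x'|)^{-1/2}$. Now integrate over $s$.
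\end{proof}

For a chain $A$ of length $j$ and a function $\varphi$, let $A^\varphi$ be the sum of the $j$ products obtained by replacing one factor $M_s$ with $M_s\varphi M_s$. This is the derivative of $A$ under $H_0\mapsto H_0-t\varphi$ in the factors $M_\pm$. Part (iv) of the next lemma is a form of the loop cancellation of Dzyaloshinskii and Larkin \cite{DL}.

\begin{lemma}\label{lem:chains}
Let $A$ and $A'$ be chains of sizes $\varepsilon$ and $\varepsilon'$.
\begin{enumerate}
\item[(i)] $\|A\|_{1\to4}\le C\varepsilon\llog^C$. If $A$ has length at least two, then $\varepsilon^{-1}\diag A$ is smooth.
\item[(ii)] The matrix element of $\lambda^2A\circ A'$ between normalized plane waves $\psi_q,\psi_{q'}$ is bounded by $C_k\varepsilon\varepsilon'(1+L|q-q'|)^{-k}$. Moreover,
\begin{equation}\label{vertexbounds}
\|\lambda^2A\circ A'\|\le C\varepsilon\varepsilon'\,,\qquad\|\lambda^2A\circ A'\|_\HS\le C\varepsilon\varepsilon'\delta^{-1}\llog^C\,.
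\end{equation}
\item[(iii)] Suppose that all signs in $A$ and $A'$ are equal. Then $\|\lambda^2A\circ A'\|\prec\lambda^{1/2}$. If $A$ has length at least two, then $A_{xx}\prec\lambda^2$.
\item[(iv)] $\|\lambda^2\diag A^\varphi\|_2\prec\lambda^{1/2}\|\varphi\|_2$. If $|q|\le\lambda^2$ and $Y$ is slow of size $1$, then $N^{-1}\Tr(A^{\psi_q}Y)\prec\lambda^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{lem:loop} (iv) and (i). Next, $(A\circ A')\psi_q=\diag(A\psi_qA'^{\,T})$. The Fourier coefficient of $\lambda^2$ times this function at $q'$ is a sum of loop integrals, in which the slow operators carry total momentum $q'-q$. So Lemma \ref{lem:loop} (i) gives the bound on the matrix elements. Schur's test gives the operator norm, and part (i) gives the Hilbert--Schmidt norm.

For the remaining bounds we apply Lemma \ref{lem:loop} (iii) if $|q|>2\lambda^{3/2}$, and Lemma \ref{lem:loop} (ii) otherwise. We take $r=C\lambda^2$ when all momenta are $O(\lambda^2)$. It remains to check that the main term in Lemma \ref{lem:loop} (ii) vanishes. In (iii) all poles lie in one half-plane. In (iv) the $j$ insertions have the same numerator $y$, up to $O(r)$. With $F(s)=\prod_i(s+q_i\cdot v-\zeta_{s_i})^{-1}$, their sum telescopes to
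\[
\frac{F(s)-F(s+q\cdot v)}{q\cdot v}\,,
\]
which is read as $-F'(s)$ if $q\cdot v=0$. The integral over $s$ is zero.
\end{proof}

Since the density of states is smooth near $E$, we have $(M_+)_{xx}=m+O(\lambda^2)$. By (iii),
\begin{equation}\label{Mxx}
M_{xx}-m\prec\lambda^2\,.
\end{equation}

We shall also need limits. For fixed $Lq$ and $Lq'$, setting all $q_i$ to zero in the denominators of Lemma \ref{lem:loop} (ii) causes an error $O(\delta\varepsilon\varepsilon')$. By the decay in Lemma \ref{lem:chains} (ii), convergence of matrix elements implies strong convergence. This gives the following \emph{freezing rule}. Let $A(\xi,p,s)$ be obtained from $A$ by replacing $M_\pm$ with $(s-\zeta_\pm)^{-1}$ and each slow factor with its symbol $\sum_qe^{\ii Lq\cdot\xi}y_q(p)$. Then $\lambda^2A\circ A'$ equals multiplication by
\begin{equation}\label{freeze}
\lambda^2\nu\,\Big\langle\int_\R A(\xi,p,s)\,A'(\xi,-p,s)\,\dd s\Big\rangle\,,
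\end{equation}
up to $\varepsilon\varepsilon'$ times an operator that tends strongly to zero. The function $\lambda^2\diag A$ is given by the same rule without the factor $A'$. The integrals we need are
\begin{equation}\label{integrals}
\lambda^2\nu\int\frac{\dd s}{(s-\zeta_+)^2(s-\zeta_-)}=\frac\ii\Gamma\,,\qquad\lambda^2\nu\int\frac{\dd s}{(s-\zeta_+)^2(s-\zeta_-)^2}=\frac2{\Gamma^2}\,.
\end{equation}

\subsection{The diffusion operator}
Let $P=\lambda^2M\circ\bar M$. This is a symmetric matrix with nonnegative entries.

\begin{lemma}\label{lem:diffusion}
We have $\|P\|\le1-c\delta^2$. The operator $\cG_\lambda=\delta^2(1-P)^{-1}$ converges to $\cG$ in operator norm, and $P\cG_\lambda\to\cG$ in Hilbert--Schmidt norm. If $h$ is smooth, then so is $\cG_\lambda h$.
\end{lemma}

\begin{proof}
Write $P=P_*-\delta^2\cW$, where $P_*=\lambda^2M_+\circ M_-$. By Lemma \ref{lem:chains} (ii), $\cW$ is bounded in each Sobolev space $H^k(\MM)$. By \eqref{freeze} and \eqref{integrals}, the part of $P$ linear in $\gamma$ is asymptotically $2\re(\ii\gamma\cdot\ii/\Gamma)=-2\gamma/\Gamma$. Hence $\cW\to w$ strongly, and also $P\to1$ strongly.

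By Lemma \ref{lem:loop} (ii) and (iii), $P_*$ is a multiplier with symbol
\[
\Big\langle\frac{\Gamma^2}{\Gamma^2+(q\cdot v)^2}\Big\rangle+O\big(\lambda^{1/2}\llog^2\big)\,,
\]
and the error is $o(\delta^2)$. We have $\langle(q\cdot v)^2\rangle=\Gamma^2\delta^2|Lq|^2$. So the symbol of $\cR=(1+\delta^{-2}(1-P_*))^{-1}$ satisfies
\begin{equation}\label{Rsymbol}
0<\cR(q)\le C(1+|Lq|^2)^{-1}+C\delta^2\,,
\end{equation}
and $\cR\to\cR_\infty=(1-\Delta)^{-1}$ in norm. Now
\[
\delta^{-2}(1-P)=\cR^{-1/2}\big(1+\cR^{1/2}(\cW-1)\cR^{1/2}\big)\cR^{-1/2}\,.
\]
Since $\cR_\infty$ is compact, the middle factor converges in norm. Its limit is strictly positive because $-\Delta+w\ge c(1-\Delta)$. Hence $1-P\ge c\delta^2$ and $\cG_\lambda\to\cG$ in norm. As $P$ has nonnegative entries, its norm is its largest eigenvalue.

For the other claims we use $\cG_\lambda=\cR\,(1-(\cW-1)\cG_\lambda)$. By \eqref{Rsymbol} and \eqref{vertexbounds}, the restriction of $P\cR$ to $L|q|\ge k$ has Hilbert--Schmidt norm at most $C/k+C\delta\llog^C$. Therefore $P\cR\to\cR_\infty$, and then $P\cG_\lambda\to\cG$, in that norm. Finally, for $f=\cG_\lambda h$ the same identity gives
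\[
\|f\|_{H^{k+2}}\le C_k\big(\|h\|_{H^{k+2}}+\|f\|_{H^k}+\delta^2\|f\|_{H^{k+2}}\big)\,.
\]
We absorb the last term and use induction on $k$.
\end{proof}

\subsection{Currents and the generating function}
Define the lattice voltage $f$ and three operators built from it:
\begin{gather*}
f=(1-P)^{-1}P(2\gamma_2/\Gamma)\,,\qquad J=[H_0,f]\,,\\
B=J+2\ii(\gamma_2-\gamma f)\,,\qquad\chi=\gamma_1f^2+\gamma_2(1-f)^2\,.
\end{gather*}
By Lemma \ref{lem:diffusion}, $f$ is real and smooth, and it converges to $u$ with all derivatives. Hence $B$ is slow of size $\delta$ and $\chi$ is slow of size $\delta^2$. Since $J$ is real and antisymmetric, $B^T=-\bar B$.

\begin{lemma}\label{lem:current}
We have $g=X+\Tr[J,f]\re G$, where
\begin{equation}\label{defX}
X=-\Tr GB\bar G\bar B+4\Tr\chi\im G\,.
\end{equation}
\end{lemma}

\begin{proof}
Set $\mathsf H=H-E-\ii\gamma$ and $h=1-f$. We have $\mathsf Hf-f\mathsf H^*=B-2\ii\gamma_2$ and $\mathsf H^*h-h\mathsf H=2\ii\gamma_1-\bar B$. Multiplying by resolvents gives
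\[
2\ii G\gamma_2\bar G=GB\bar G+Gf-f\bar G\,,\qquad2\ii\bar G\gamma_1G=\bar G\bar BG+hG-\bar Gh\,.
\]
Inserting the first identity and then the second into \eqref{defg} yields
\[
g=-\Tr GB\bar G\bar B-\Tr(BhG-hB\bar G)+4\Tr\gamma_1f\im G\,.
\]
Since $G$ is symmetric, only the symmetric parts of $Bh$ and $hB$ contribute. So the middle term equals $\Tr[J,f]\re G+4\Tr(\gamma_2-\gamma f)h\im G$. Finally, $\gamma_1f+(\gamma_2-\gamma f)h=\chi$.
\end{proof}

Let $a,b$ be commuting symbols with $a^2=b^2=0$, and let $[ab]$ extract the coefficient of $ab$. Bold letters denote operators on $\ell^2(\T)\otimes\mathbb C^2$ that are polynomials in these symbols. We label the basis of $\mathbb C^2$ by \emph{charges} $\pm$, and write $\tr$ for the trace over $\mathbb C^2$. A \emph{component} is the $\T\times\T$ matrix obtained by fixing a monomial and the charges. Norms of bold operators are sums of the norms of their components. The $2\times2$ block at $(x,y)$ is $\bG_{xy}$, and $|\bG_{xy}|^2$ is the sum of the squared moduli of its components. Define
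\begin{equation}\label{defH}
\bH=\begin{pmatrix}\mathsf H-2\ii ab\,\chi&aB\\ b\bar B&\mathsf H^*+2\ii ab\,\chi\end{pmatrix}\,,\qquad\bG=\bH^{-1}\,.
\end{equation}
By \eqref{defX},
\begin{equation}\label{Xlogdet}
X=[ab]\log\det\bH\,,\qquad\bH(a,b)^T=\bH(-b,-a)\,.
\end{equation}
The components of $\bG$ are finite sums of alternating products of $G,\bar G$ with $B,\bar B,\chi$. The complex conjugate of a component is again a component.

Set $\mu=\diag(MB\bar M\bar BM)$ and $U=-2\ii\chi-\lambda^2\mu$. By Lemma \ref{lem:chains} (i), $U$ is slow of size $\delta^2$. The deterministic approximation of $\bG$ is
\begin{equation}\label{defM}
\bM=(\bH-\lambda V-\lambda^2\bfm)^{-1}\,,\qquad\bfm=\begin{pmatrix}m+ab\,\mu&0\\0&\bar m+ab\,\bar\mu\end{pmatrix}\,.
\end{equation}
Its nonzero components are $M$ and
\begin{equation}\label{Mcomp}
[a]\bM^{+-}=-MB\bar M\,,\qquad[ab]\bM^{++}=MB\bar M\bar BM-MUM\,,
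\end{equation}
together with their complex conjugates $\bar M$, $[b]\bM^{-+}$ and $[ab]\bM^{--}$. So a component of degree $n$ is a sum of chains of size at most $\delta^n$. Also $\bM(a,b)^T=\bM(-b,-a)$.

\begin{lemma}\label{lem:dyson}
We have $\bM_{xx}-\bfm_x\prec\lambda^2$ and $[ab]\tr\bfm_x\prec\lambda^2$.
\end{lemma}

\begin{proof}
In degree zero the first claim is \eqref{Mxx}. In degree two it follows from Lemma \ref{lem:chains} (iii) applied to $MUM$. In degree one we use $M^{-1}f-f\bar M^{-1}=B-\ii(\Gamma f+2\gamma_2)$. By the definition of $f$, this gives
\[
\diag MB\bar M=-2\ii f\im\diag M+2\pi\ii\nu\,P(f+2\gamma_2/\Gamma)=2\ii f\,(\pi\nu-\im\diag M)\prec\lambda^2\,.
\]
For the second claim, $\sum_x\psi_q(x)(\mu+\bar\mu)(x)=\Tr\big((MB\bar M)^{\psi_q}\bar B\big)$. By Lemma \ref{lem:chains} (iv), the Fourier coefficients of $\mu+\bar\mu$ with $|q|\le\lambda^2$ are $\prec\lambda^2$. Their number is $\prec1$, and the other coefficients are negligible.
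\end{proof}

\section{The local law and the proof of Theorem \ref{thm:gap}}\label{sec:local}

\subsection{A priori bounds}
Our concentration tool is the matrix Poincar\'e inequality \cite{HT}, applied to the Hermitian dilation. Let $F$ be a smooth $n\times n$ matrix function of independent standard Gaussians, with bounded derivatives. Then for each $p\in\mathbb N$,
\begin{equation}\label{poincare}
\E\|F-\E F\|^{2p}\le C_p\,n\;\E\Big(\Big\|\sum_z\partial_zF\,\partial_zF^*\Big\|+\Big\|\sum_z\partial_zF^*\,\partial_zF\Big\|\Big)^p\,.
\end{equation}
For $n\le CN$ and large $p$, the factor $n^{1/2p}$ is smaller than any given power of $\lambda^{-1}$. We write $\partial_z=\partial/\partial V_z$, so that $\partial_z\bG_{xy}=-\lambda\bG_{xz}\bG_{zy}$.

Let $R=|H_0-E-\ii\lambda^2|^{-1/2}$ and $\|A\|_R=\|R^{-1}AR^{-1}\|$. We claim that $\|R\|_{2\to6}^2\le C\llog$. Indeed, by the Stein--Tomas theorem \cite{Ste}, the spectral density of $H_0$ on $\Z^2$ is bounded from $\ell^{6/5}$ to $\ell^6$, uniformly near $E$. Integrating against $|s-E-\ii\lambda^2|^{-1}$ gives the claim on $\Z^2$. The kernel of $R^2$ is negligible at distances of order $L$, so the bound passes to $\T$.

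Since $\|R\|\le\lambda^{-1}$, interpolation gives $\|R\|_{2\to4}\prec\lambda^{-1/4}$. Therefore, for $p,q\in\{2,4,\infty\}$ and $p'$ dual to $p$,
\begin{equation}\label{pq}
\|A\|_{p'\to q}\prec r_pr_q\|A\|_R\,,\qquad r_2=\lambda^{-1}\,,\quad r_4=\lambda^{-1/4}\,,\quad r_\infty=1\,.
\end{equation}
We also have
\begin{equation}\label{product}
\|AYA'\|_R\le\lambda^{-2}\|A\|_R\,\|Y\|\,\|A'\|_R\,.
\end{equation}

For $\theta\in[0,1]$ let $G_\theta=(M^{-1}+\sqrt\theta\lambda V+\theta\lambda^2m)^{-1}$. Then $G_0=M$, $G_1=G$, and $\|G_\theta\|\le1/\eta$.

\begin{lemma}\label{lem:apriori}
If $\|G_\theta\|\prec\lambda^{-2}$, then $\|G_\theta\|_R\prec1$. In particular, $\|M\|_R\prec1$.
\end{lemma}

\begin{proof}
Let $z_0=E+\ii\lambda^{2-\rho}$ and $R_0=|H_0-z_0|^{-1/2}\le R$. The matrix $F=\sqrt\theta\lambda R_0VR_0$ satisfies
\[
\Big\|\sum_z(\partial_zF)^2\Big\|\le\lambda^2(R_0^2)_{00}\|R_0\|^2\le C\lambda^\rho\llog\,.
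\]
By \eqref{poincare}, $\|F\|\le1/2$ with overwhelming probability. The matrix $R_0(H_0-z_0)R_0$ is unitary. So $G'=(H_0+\sqrt\theta\lambda V-z_0)^{-1}$ satisfies $\|G'\|_R\le2$. We have $G_\theta=G'+G'YG'+G'YG_\theta YG'$ with $\|Y\|\prec\lambda^2$, and the claim follows from \eqref{product}.
\end{proof}

\subsection{The self-consistent equation}
We need the local law for one pair $(\bH,\bfm)$ besides \eqref{defH} and \eqref{defM}. Call a pair \emph{admissible} if
\[
\bH=\begin{pmatrix}\mathsf H&0\\0&\mathsf H^*\end{pmatrix}+\mathbf Y\,,\qquad\bfm=\begin{pmatrix}m&0\\0&\bar m\end{pmatrix}+\bfm'\,,
\]
and the following conditions hold. The operator $\mathbf Y$ and the function $\bfm'$ are deterministic, have no term of degree zero, and satisfy $\|\mathbf Y\|\prec\lambda^2$ and $\|\bfm'\|\prec1$. Moreover, $\bM=(\bH-\lambda V-\lambda^2\bfm)^{-1}$ satisfies $\bM_{xx}-\bfm_x\prec\lambda^2$. Our main pair is admissible by Lemma \ref{lem:dyson}. Set
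\[
\cD=\diag\bG-\bfm\,,\qquad\bd=\E\cD\,,\qquad\bW=\lambda^2\bM\cD\bG\,,\qquad\cS\mathbf h=\lambda^2\diag(\bM\mathbf h\bM)\,,
\]
where $\diag$ keeps the $2\times2$ blocks. Gaussian integration by parts in $\bG=\bM-\bM(\lambda V+\lambda^2\bfm)\bG$ gives
\begin{equation}\label{EG}
\E\bG=\bM+\E\bW\,.
\end{equation}

\begin{proposition}[Local law]\label{prop:local}
For all $\eta\in[\lambda^{100},\eta_*]$ and every admissible pair,
\[
\|\bG\|_R\prec1\,,\qquad\|\cD\|\prec\lambda^{1/2}\,,\qquad\|\bW\|_R\prec\lambda^{1/2}\,.
\]
\end{proposition}

We first prove the proposition for $\eta=\eta_*$. The extension to smaller $\eta$ is given in Section \ref{sec:removal}.

The degree-zero part of $\cS$ acts on each of the four entries of $\mathbf h$ by a matrix whose entries are bounded in modulus by those of $P$. By Lemma \ref{lem:diffusion}, $(1-P)^{-1}$ has norm at most $C\delta^{-2}$ on $\ell^2$. The same holds on $\ell^\infty$, because its entries are nonnegative and $\cG_\lambda1$ is smooth. The other components of $\cS$ are $\prec1$ on both spaces, by \eqref{pq} and Cauchy--Schwarz. The expansion in $a,b$ terminates, and so
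\begin{equation}\label{stability}
\|(1-\cS)^{-1}\|_{2\to2}+\|(1-\cS)^{-1}\|_{\infty\to\infty}\prec1\,.
\end{equation}

Suppose that $\|G\|\prec\lambda^{-2}$. Then $\|\bG\|_R\prec1$ by Lemma \ref{lem:apriori} and \eqref{product}. The gradient of $\bG_{xx}$ has norm at most $C\lambda\|\bG\|_{1\to4}\|\bG^T\|_{1\to4}\prec\lambda^{1/2}$. Hence $\|\cD-\bd\|\prec\lambda^{1/2}$ by \eqref{poincare}. We insert this into \eqref{EG}, iterate once, and take the diagonal. The result is
\begin{equation}\label{sce}
(1-\cS)\bd=\lambda^4\diag(\bM\bd\bM\bd\,\E\bG)+O_\prec(\lambda^{1/2})\,.
\end{equation}
Let $d_k$ be the largest supremum norm of a component of $\bd$ of degree at most $k$. We know that $d_k\prec1$, and \eqref{stability} gives
\begin{equation}\label{dk}
d_k\prec\lambda^{1/2}+\sum_{i+j\le k}d_i\,d_j\,.
\end{equation}
So $d_0\prec\lambda^{1/2}$ implies $d_1\prec\lambda^{1/2}$, and then $d_2\prec\lambda^{1/2}$. The bound on $\bW$ follows from \eqref{product}.

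Now let $\eta=\eta_*$, so that $\|G_\theta\|\prec\lambda^{-2}$ for all $\theta$. The derivation of \eqref{sce} applies to $G_\theta$, with $\theta\lambda^2$ in place of $\lambda^2$. Thus $d_0(\theta)=\max_x|\E(G_\theta)_{xx}-m|$ satisfies $d_0\prec\lambda^{1/2}+d_0^2$, uniformly in $\theta$. It is continuous in $\theta$, and $d_0(0)\prec\lambda^2$ by \eqref{Mxx}. Hence $d_0(1)\prec\lambda^{1/2}$, which proves Proposition \ref{prop:local} for $\eta=\eta_*$.

\subsection{Removal of the absorption}\label{sec:removal}
At $\eta=\eta_*$ the trivial bound is $\|G\|\le1/\eta_*$. We shall improve it by a constant factor, and this will be enough to reach $\eta=0$.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $\eta=\eta_*$ and $h=(1-P)^{-1}P1$, so that $0\le h\le C\delta^{-2}$. Consider the pair whose only terms of positive degree are $\mathbf Y^{+-}=-a\lambda^2$ and $\bfm^{+-}=ah$. It is admissible, because $\diag[a]\bM^{+-}=P(1+h)=h$. For this pair $[a]\bG^{+-}=\lambda^2GG^*$. So the local law gives, with overwhelming probability,
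\begin{equation}\label{dwell}
\max_x\,(GG^*)_{xx}\le C\lambda^{-2}\delta^{-2}\le C/E_c\,.
\end{equation}

Let $s=\eta_*/\im m$. Write $\lambda V=\sqrt{\lambda^2-s}\,V'+\sqrt s\,V''$ with independent standard Gaussian potentials $V'$ and $V''$. Let $\E''$ denote the expectation over $V''$, and set
\[
G'=\big(H_0+\sqrt{\lambda^2-s}\,V'-E-\ii\gamma-sm\big)^{-1}\,.
\]
Since $\gamma+s\im m\ge2\eta_*$, we have $\|G'\|\le1/(2\eta_*)$. Integration by parts in $V''$ gives
\[
\E''G=G'+sG'\,\E''[(\diag G-m)G]\,.
\]
By the local law, $\eta_*\|\E''G\|\le\frac12+O_\prec(\lambda^{1/2})$.

Next we apply \eqref{poincare} to $G$ as a function of $V''$. By \eqref{dwell}, with overwhelming probability,
\[
\Big\|\sum_z\frac{\partial G}{\partial V''_z}\frac{\partial G^*}{\partial V''_z}\Big\|=s\,\big\|G\,\diag(GG^*)\,G^*\big\|\le\frac{Cs}{E_c\,\eta_*^2}\le\frac{C\delta}{\eta_*^2}\,.
\]
The other ordering has the same norm, since $G$ is symmetric. As $\delta\le C\lambda^\tau$, we conclude that $\eta_*\|G-\E''G\|\le1/10$ with overwhelming probability. Hence $\eta_*\|G\|\le2/3$. A Neumann series in $\eta_*-\eta$ now bounds the resolvent by $2/\eta_*$ for all $\eta\in[0,\eta_*]$.
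\end{proof}

Theorem \ref{thm:gap} shows that $\|G\|\prec\lambda^{-2}$ for all $\eta\in[\lambda^{100},\eta_*]$. So \eqref{dk} holds uniformly in this range. The quantity $d_0$ is continuous in $\eta$, and it is $\prec\lambda^{1/2}$ at $\eta_*$. This completes the proof of Proposition \ref{prop:local}.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:ideal}}\label{sec:proof}

In this section $\eta=\lambda^{100}$, and $\bG,\bM$ are given by \eqref{defH} and \eqref{defM}. Our goal is the following result on the variable $X$ of Lemma \ref{lem:current}, which is a real function of $V$ with bounded derivatives.

\begin{proposition}\label{prop:main}
We have $\Var X\to\sigma^2$. Moreover, $\|\nabla^2X\|\prec\lambda^{1/2}$ and $\E\|\nabla X\|_2^2\prec1$.
\end{proposition}

\subsection{The two-particle kernel}
For $t\in[0,1]$ let $\tilde V=tV+\sqrt{1-t^2}\,V'$, where $V'$ is an independent copy of $V$. A tilde indicates that $V$ is replaced by $\tilde V$, and that $a,b$ are replaced by new symbols $a',b'$ of the same kind. Write $(\mathbf A\boxtimes\mathbf A')_{xy}=\mathbf A_{xy}\otimes\mathbf A'_{xy}$, and define
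\[
\bT=\lambda^2\bG\boxtimes\tilde\bG\,,\qquad\bP^\sharp=\lambda^2\bM\boxtimes\tilde\bG\,,\qquad\bP=\lambda^2\bM\boxtimes\tilde\bM\,,\qquad\boldsymbol\Theta_t=\bP(1-t\bP)^{-1}\,.
\]
By \eqref{vertexbounds} and the argument for \eqref{stability}, we have $\|(1-t\bP)^{-1}\|\prec1$ and $\|\boldsymbol\Theta_t\|_\HS\prec1$.

\begin{lemma}\label{lem:T}
The following estimates hold uniformly in $t$.
\begin{enumerate}
\item[(i)] $\|\bP^\sharp-\bP\|\prec\lambda^{1/2}$ and $\|\bT-\boldsymbol\Theta_t\|\prec\lambda^{1/2}$.
\item[(ii)] $Z=\lambda^4\,\E\sum_{x,y}|\bG_{xy}|^4\prec1$. In particular, $\E\|\bT\|_\HS^2\prec1$.
\item[(iii)] $\|\E\bT-\boldsymbol\Theta_t\|_\HS\prec\lambda^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with concentration. The derivative of a component of $\bT$ or $\bP^\sharp$ with respect to $V_z$ or $V'_z$ is a bounded combination of matrices
\[
F_z=\lambda^3\,\Phi_z\,A\,\Phi'_z\,.
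\]
Here $A$ is a component of $\bG$, $\tilde\bG$ or $\bM$. The matrices $\Phi_z$ and $\Phi'_z$ are diagonal, and each carries the $z$th column or row of a component of $\bG$ or $\tilde\bG$. By \eqref{pq} and H\"older's inequality,
\[
\|A\Phi'_z\|\le\|A\|_{4/3\to2}\,\|\diag\Phi'_z\|_4\prec\lambda^{-3/2}\,,\qquad\Big\|\sum_z\Phi_z\Phi_z^*\Big\|\prec\lambda^{-2}\,.
\]
So $\|\sum_zF_zF_z^*\|\prec\lambda^6\lambda^{-3}\lambda^{-2}=\lambda$, and likewise for the other ordering. By \eqref{poincare},
\begin{equation}\label{conc}
\|\bT-\E\bT\|+\|\bP^\sharp-\E\bP^\sharp\|\prec\lambda^{1/2}\,.
\end{equation}

We shall use Schur's inequality $\|A\circ A'\|\le\|A\|_{2\to\infty}\|A'\|_{1\to2}$. With \eqref{pq} it gives $\|\bT\|\prec1$. By \eqref{EG} we have $\E\bP^\sharp-\bP=\lambda^2\bM\boxtimes\E\tilde\bW$, whose norm is $\prec\lambda^{1/2}$. This proves the first claim in (i).

Next, insert $\bG=\bM-\bM(\lambda V+\lambda^2\bfm)\bG$ into the first factor of $\bT$ and integrate by parts. The derivative falls either on $\bG$, which produces $\bW$, or on $\tilde\bG$, which produces a factor $t$. We obtain the exact identity
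\[
\E\bT=\E\big[\bP^\sharp+\lambda^2\bW\boxtimes\tilde\bG+t\,\bP^\sharp\bT\big]\,.
\]
Equivalently,
\begin{equation}\label{Teq}
(1-t\bP)(\E\bT-\boldsymbol\Theta_t)=\lambda^2\bM\boxtimes\E\tilde\bW+\lambda^2\,\E\big[\bW\boxtimes\tilde\bG\big]+t\,\E\big[(\bP^\sharp-\bP)\bT\big]\,.
\end{equation}
Each term on the right has operator norm $\prec\lambda^{1/2}$. Together with \eqref{conc}, this proves (i).

For (ii), let $T_+$ be the matrix with entries $\lambda^2|\bG_{xy}|^2$. It is symmetric by \eqref{Xlogdet}, and $Z=\E\|T_+\|_\HS^2$. It is also a sum of components of $\bT$ at $t=1$. So by (i) there is a deterministic matrix $\Theta_+$ with $\|T_+-\Theta_+\|\prec\lambda^{1/2}$ and $\|\Theta_+\|_\HS\prec1$. The scalar case of \eqref{poincare} gives
\[
\E|\bG_{xy}-\E\bG_{xy}|^4\le C\,\E\Big(\lambda^2\sum_z|\bG_{xz}|^2|\bG_{zy}|^2\Big)^2=C\lambda^{-4}\,\E\big((T_+^2)_{xy}\big)^2\,.
\]
By Lemma \ref{lem:chains} (i) and \eqref{pq},
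\begin{equation}\label{l4}
\lambda^4\sum_{x,y}|\bM_{xy}|^4\prec1\,,\qquad\lambda^4\sum_{x,y}|\bW_{xy}|^4\prec\lambda\,.
\end{equation}
Using \eqref{EG}, we therefore get
\[
Z\prec1+\E\Tr T_+^4\prec1+\E\,\|T_+-\Theta_+\|^2\|T_+-\Theta_+\|_\HS^2\prec1+\lambda Z\,.
\]
This proves (ii).

For (iii), we take Hilbert--Schmidt norms in \eqref{Teq}. The first two terms are $\prec\lambda^{1/4}$ by Cauchy--Schwarz, \eqref{l4} and (ii). The third is $\prec\lambda^{1/2}$ by (i) and (ii).
\end{proof}

\subsection{Interpolation to third order}
By Gaussian integration by parts, the $k$th derivative of $t\mapsto\E X(V)X(\tilde V)$ is $\E\,\nabla^kX(V)\cdot\nabla^kX(\tilde V)$. Taylor's formula gives
\begin{equation}\label{taylor}
\Var X=\|\E\nabla X\|_2^2+\frac12\|\E\nabla^2X\|_\HS^2+\int_0^1\frac{(1-t)^2}2\,\E\,\nabla^3X(V)\cdot\nabla^3X(\tilde V)\,\dd t\,.
\end{equation}
Differentiating \eqref{Xlogdet}, we find
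\begin{equation}\label{derivatives}
\begin{gathered}
\partial_xX=\lambda\,[ab]\tr\bG_{xx}\,,\qquad\partial_x\partial_yX=-\lambda^2\,[ab]\tr\bG_{xy}\bG_{yx}\,,\\
\partial_x\partial_y\partial_zX=2\lambda^3\,[ab]\tr\bG_{xy}\bG_{yz}\bG_{zx}\,.
\end{gathered}
\end{equation}
In the last formula, the two orientations of the triangle contribute equally by the symmetry in \eqref{Xlogdet}. (In physical terms, the diffuson and the cooperon give the same contribution.) Consequently,
\[
\nabla^3X(V)\cdot\nabla^3X(\tilde V)=4\,[aba'b']\Tr\bT^3\,.
\]
We replace the three factors $\bT$ by $\boldsymbol\Theta_t$ one at a time. Each time we estimate the difference in operator norm and the other two factors in Hilbert--Schmidt norm. By Lemma \ref{lem:T}, $\E\Tr\bT^3=\Tr\boldsymbol\Theta_t^3+O_\prec(\lambda^{1/2})$. For $|x|<1$ we have
\[
\int_0^1\frac{(1-t)^2x^3}{(1-tx)^3}\,\dd t=-\log(1-x)-x-\frac{x^2}2\,.
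\]
The degree-zero part of $\bP$ has norm less than one, so this identity applies to $\bP$. Hence the integral in \eqref{taylor} equals
\begin{equation}\label{Vmain}
\mathcal V_{\rm main}+O_\prec(\lambda^{1/2})\,,\qquad\mathcal V_{\rm main}=2\,[aba'b']\Tr\Big(-\log(1-\bP)-\bP-\tfrac12\bP^2\Big)\,.
\end{equation}

\subsection{The leading term}

\begin{lemma}\label{lem:leading}
$\mathcal V_{\rm main}\to\sigma^2$.
\end{lemma}

\begin{proof}
Write $\bP=\bP_0+\bP'$, where $\bP_0$ has degree zero. We call the coefficient in $\bP'$ of a monomial of degree $n$ a \emph{vertex} of degree $n$. By \eqref{vertexbounds}, it has operator norm at most $C\delta^n$ and Hilbert--Schmidt norm at most $C\delta^{n-1}\llog^C$. In particular, $[aba'b']\Tr\bP^2=O(\delta^2\llog^C)=o(1)$.

The operator $\bP_0$ is diagonal in the pair of charges. It equals $P$ on the \emph{soft} sectors $(+-)$ and $(-+)$. On the sectors $(++)$ and $(--)$ it has norm $o(1)$, by Lemma \ref{lem:chains} (iii). So
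\[
\bK=(1-\bP_0)^{-1}=\bK_{\rm reg}+\bK_{\rm sing}\,,
\]
where $\|\bK_{\rm reg}\|\le C$, and $\bK_{\rm sing}$ equals $P(1-P)^{-1}$ on the soft sectors and zero on the others. By Lemma \ref{lem:diffusion}, $\delta^2\bK_{\rm sing}\to\cG$ in Hilbert--Schmidt norm on each soft sector. Expanding the logarithm gives
\[
\tfrac12\mathcal V_{\rm main}=[aba'b']\Big(\Tr\bP_0\bK\bP'+\sum_{j=2}^4\frac1j\Tr(\bK\bP')^j\Big)+o(1)\,.
\]
The first trace contributes $O(\delta^{-2}\cdot\delta^3\llog^C)=o(1)$.

In the other traces we split each $\bK$. The degrees of the vertices add up to four. A term without $\bK_{\rm sing}$ is $O(\delta^2\llog^C)$, as we see by taking two vertices in Hilbert--Schmidt norm. A term with exactly one $\bK_{\rm sing}$ is $O(\delta\llog^C)$, as we see by taking that factor and one vertex in Hilbert--Schmidt norm.

Vertices of odd degree exchange soft and non-soft sectors, while vertices of even degree preserve the two classes. So in each remaining term there are exactly two factors $\bK_{\rm sing}$, and each of the two segments between them has total degree two. The powers of $\delta$ cancel. By the Hilbert--Schmidt convergence of $\delta^2\bK_{\rm sing}$, it suffices to find the strong limits of the vertices of degree $n\le2$, divided by $\delta^n$.

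We use the freezing rule and \eqref{Mcomp}. Set $\beta=v\cdot\nabla u/L$. It is odd in $p$, and $\langle\beta^2\rangle=\Gamma^2\delta^2\fj$. Both $B$ and $\bar B$ have symbol $-\ii\beta+o(\Gamma\delta)$. By \eqref{integrals},
\[
\lambda^2\mu=-\ii\Gamma\delta^2(\fj+o(1))\,,\qquad U=\ii\Gamma\delta^2(2\fj-\fe+o(1))\,.
\]
The limits are then as follows.
\begin{itemize}
\item The vertices of degree one are linear in $\beta$, so their limits vanish.
\item The vertex $ab$ acts on the sector $(+-)$ by $\lambda^2(MB\bar M\bar BM-MUM)\circ\bar M$. Its frozen value is $-2\Gamma^{-2}\langle\beta^2\rangle-\ii U/\Gamma$, so its limit is $-\fe$. By conjugation the same holds on $(-+)$. The same is true of the vertex $a'b'$.
\item The vertex $ab'$ maps $(-+)$ to $(+-)$ by $\lambda^2(MB\bar M)\circ(\bar M\bar BM)$. Its frozen value is $2\Gamma^{-2}\langle\beta^2\rangle$, so its limit is $2\fj$. The vertex $ba'$ maps $(+-)$ to $(-+)$, with the same limit.
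\item The vertices $aa'$ and $bb'$ vanish on the soft sectors.
\end{itemize}
Only $j=2$ survives. Summing over ordered pairs of vertices and over sectors gives
\[
\tfrac12\mathcal V_{\rm main}\;\longrightarrow\;\tfrac12\Big(2\cdot2\Tr(\cG\fe)^2+2\Tr(2\cG\fj)^2\Big)=\tfrac12\sigma^2\,.\qedhere
\]
\end{proof}

\subsection{The error terms: first and second derivatives}
Identify $\mathbb C^2\otimes\mathbb C^2$ with the space of $2\times2$ matrices. Set $t=1$ and substitute $(a',b')=(-b,-a)$. By \eqref{Xlogdet}, this turns $\bT$, $\bP^\sharp$ and $\bP$ into the maps
\[
\mathbf h\mapsto\lambda^2\diag(\bG\mathbf h\bG)\,,\qquad\mathbf h\mapsto\lambda^2\diag(\bM\mathbf h\bG)\,,\qquad\cS\,,
\]
respectively. So Lemma \ref{lem:T} applies to these maps.

\begin{lemma}\label{lem:low}
We have $\|\E\nabla X\|_2^2\prec\lambda$, $\|\nabla^2X\|\prec\lambda^{1/2}$, and $\|\E\nabla^2X\|_\HS=o(1)$.
\end{lemma}

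\begin{proof}
By \eqref{EG} and Lemma \ref{lem:dyson},
\[
(1-\cS)\bd=\lambda^2\,\E\diag\big(\bM\cD(\bG-\bM)\big)+O_\prec(\lambda^2)\,.
\]
By \eqref{stability} and Lemma \ref{lem:T} (i), it follows that $\|\bd\|_2\prec1+\lambda^{1/2}(\E\|\cD\|_2^2)^{1/2}$. The Poincar\'e inequality and Lemma \ref{lem:T} (ii) give
\[
\E\|\cD\|_2^2\le C\|\bd\|_2^2+C\lambda^{-2}Z\prec\|\bd\|_2^2+\lambda^{-2}\,.
\]
Hence $\|\bd\|_2\prec\lambda^{-1/2}$. By \eqref{derivatives}, $\E\partial_xX=\lambda\,[ab]\tr(\bfm_x+\bd_x)$. So Lemma \ref{lem:dyson} yields $\|\E\nabla X\|_2^2\prec\lambda^2(N\lambda^4+\lambda^{-1})\prec\lambda$.

Let $\iota$ map a scalar function $\varphi$ to $\varphi$ times the $2\times2$ identity matrix. By \eqref{derivatives} and Lemma \ref{lem:T},
\[
-\nabla^2X=[ab]\tr\,\cS\iota+[ab]\tr\,\cS(1-\cS)^{-1}\cS\iota+\mathcal E\,,
\]
where $\|\mathcal E\|\prec\lambda^{1/2}$ and $\|\E\mathcal E\|_\HS\prec\lambda^{1/4}$. If a component of $\bM$ is a sum of chains $A$, then the same component of $\bM\varphi\bM$ is the sum of the $A^\varphi$. So Lemma \ref{lem:chains} (iv) gives $\|\cS\iota\|\prec\lambda^{1/2}$, and the bound on $\|\nabla^2X\|$ follows.

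Since $\|\cS\|_\HS\prec1$, the second term on the right has Hilbert--Schmidt norm $\prec\lambda^{1/2}$. The first term has degree two. By \eqref{vertexbounds} its Hilbert--Schmidt norm is $O(\delta\llog^C)=o(1)$.
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{prop:main} and Theorem \ref{thm:main}}\label{sec:conclusion}
By \eqref{taylor}, \eqref{Vmain} and Lemmas \ref{lem:leading} and \ref{lem:low}, we have $\Var X\to\sigma^2$. The Poincar\'e inequality and Lemma \ref{lem:T} (ii) give
\[
\E\|\nabla X\|_2^2\le\|\E\nabla X\|_2^2+\E\|\nabla^2X\|_\HS^2\prec1\,.
\]
This proves Proposition \ref{prop:main}.

We have $\sigma^2>0$, because $\cG$ has a positive kernel and $\fe$ is not identically zero. Chatterjee's second-order Poincar\'e inequality \cite[Theorem 2.2]{Cha} bounds the total variation distance between $X$ and a Gaussian of the same mean and variance by
\[
\frac{2\sqrt5}{\Var X}\,\big(\E\|\nabla X\|_2^4\big)^{1/4}\big(\E\|\nabla^2X\|^4\big)^{1/4}\,.
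\]
Moreover, $\Var\|\nabla X\|_2^2\le4\,\E\|\nabla^2X\|^2\|\nabla X\|_2^2\prec\lambda$, so that $\E\|\nabla X\|_2^4\prec1$. The distance is therefore $\prec\lambda^{1/2}$.

We now pass from $X$ to $g$. We have $\|[J,f]\|\le CL^{-2}$. So by \eqref{pq}, each derivative of $\Tr[J,f]\re G$ is $\prec\lambda^{-1}L^{-2}$, and its variance is $\prec N\lambda^{-2}L^{-4}\prec\lambda^2$. By Lemma \ref{lem:current}, parts (ii) and (iii) of Theorem \ref{thm:main} hold for $\eta=\lambda^{100}$.

For part (i), note that $g=4\sum_{x,y}\gamma_1(x)|G_{xy}|^2\gamma_2(y)$. By Lemma \ref{lem:T} (i) at $t=1$, the matrix $\lambda^2G\circ\bar G$ differs from $P(1-P)^{-1}$ by $O_\prec(\lambda^{1/2})$ in norm. So Lemma \ref{lem:diffusion} gives
\[
\E g=\lambda^{-2}E_c^2L^2\delta^{-2}\Big(\int w_1\,\cG w_2+o(1)\Big)=2\pi\nu D\Big(\int w_1u+o(1)\Big)\,.
\]
Testing $(-\Delta+w)u=w_2$ against $u$ and against $1$ shows that $\int w_1u=\int\fe$.

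Finally, by Theorem \ref{thm:gap}, passing from $\eta=\lambda^{100}$ to $\eta=0$ changes $g$ by $O(\lambda^{50})$ with overwhelming probability. In both cases $0\le g\le N$. This completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Proof of Theorem \ref{thm:ideal}}
The voltage $u$ depends only on $\xi_1$, and it minimizes $\int\fe$. Let $u_\infty$ equal $0$ on $I_1$ and $1$ on $I_2$, and be linear on the two remaining arcs. Comparison with $u_\infty$ gives $\int\fe\le\int|u_\infty'|^2$. So every weak limit point of $u$ in $H^1$ equals $0$ on $I_1$ and $1$ on $I_2$. By lower semicontinuity, $u\to u_\infty$ strongly in $H^1$ and $\int(\fe-\fj)\to0$. Therefore $\fe$ and $\fj$ both converge in $L^1$ to $|u_\infty'|^2$. This function equals $h_j^{-2}$ on the $j$th arc and zero on $I_1\cup I_2$.

Fourier transformation in $\xi_2$ gives $\cG=\bigoplus_n\cG_n$, where $\cG_n=(-\partial_1^2+4\pi^2n^2+w)^{-1}$. The kernel of $\cG_n$ is positive and decreasing in $\kappa$. For $\kappa\ge1$ it is bounded by $C/(1+|n|)$. By the same variational argument, it converges pointwise to the Dirichlet Green function of the two arcs. Dominated convergence now gives
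\[
\sigma^2\;\longrightarrow\;12\sum_{j=1,2}\;\sum_{n\in\Z}\;\sum_{m\ge1}\frac{h_j^{-4}}{(\pi^2m^2h_j^{-2}+4\pi^2n^2)^2}\;=\;\mathsf v(h_1)+\mathsf v(h_2)\,.\qed
\]

\end{document}
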